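# The linear part of the resolution of a general abelian surface of type $(1,d)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Popescu conjectured that, for $d\ge 10$, a general complex abelian surface with a polarization of type $(1,d)$ satisfies the syzygy property $N_p$ for $p=\lfloor d/2\rfloor-4$. We prove that the general surface satisfies $N_p$ when $d\ge 3p+7$, and that no surface satisfies $N_p$ when $d\le 3p+6$. The conjecture is therefore true for $d=10,11,13$ and false for every other $d\ge 10$. Earlier sufficient conditions for $N_p$ were quadratic in $p$. Both halves of the theorem come from one coordinate-free complex $\mathbb B$, built from divided and exterior powers, which resolves a syzygy bundle attached to a degenerate abelian surface.

*2020 Mathematics Subject Classification.* 13D02, 14K05.

*Key words and phrases.* Abelian surface, Buchsbaum–Rim complex, Koszul homology, property $N_p$, translation scroll.

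## Introduction.

Let $A$ be a complex abelian surface and $L$ a very ample line bundle of type $(1,d)$. Put $U=H^0(L)$ and $R=\bigoplus_m H^0(L^m)$, and let
$$\beta_{i,j}=\dim\operatorname{Tor}_i^{S_\bullet U}(R,\mathbb C)_j .$$
The embedded surface *satisfies $N_p$* if $\beta_{i,j}=0$ whenever $i\le p$ and $j\ge i+2$. Thus $N_0$ is projective normality, and $N_1$ asks in addition that the ideal be generated by quadrics.

Pareschi [16] established $N_p$ for high powers of an ample line bundle. His theorem does not apply to the primitive bundle $L$. Lazarsfeld [13] and Fuentes García [7] proved $N_0$ for the general surface with $d\ge7$. Gross and Popescu [8] proved $N_1$ for the general surface with $d\ge 10$, and conjectured that such a surface satisfies $N_{\lfloor d/2\rfloor-4}$. Lazarsfeld, Pareschi, and Popa [14], Küronya and Lozovanu [11], and Ito [9] deduced $N_p$ from local positivity. Caucci [4] deduced it from the basepoint-freeness threshold, and Rojas [18] estimated that threshold for surfaces. These methods need $d$ to be of order $p^2$. The best bound known to us is that of [18], namely $d>(p+2)^2$ for $p\ge1$.

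The conjecture is what the Hilbert function suggests. The difference $\beta_{k-1,k}-\beta_{k-2,k}$ is equal to
$$e(d,k)=d\binom{d-3}{k-1}-d\binom{d-3}{k-2}-\binom dk=\binom dk\left(\frac{k(d-k)(d-2k)}{(d-1)(d-2)}-1\right),\tag{0.1}$$
and, for $p\ge 1$, the number $e(d,p+2)$ becomes non-negative at $d=2p+8$. We prove in Theorem 7.1 that the true threshold is different:
$$\text{the general surface of type $(1,d)$ satisfies $N_p$ if and only if $d\ge 3p+7$.}\tag{0.2}$$
The failure below the threshold is quantitative. For every embedded surface of type $(1,d)$ with $2k+4\le d\le 3k$,
$$\beta_{k-2,k}\ \ge\ \frac dk\binom{2k}{3k-d}.\tag{0.3}$$

Our construction resembles Kustin's resolution of the universal ring for modules of projective dimension two [12]. He gives up minimality in exchange for a coordinate-free complex made from two divided powers and an exterior power. He checks exactness locally, filters the complex into strands which no longer involve the given maps, and computes Tor from the strands. Our complex $\mathbb B$ lives on $\mathbb P^{k-1}$, and its terms are filtered by the strands
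$$D_a\mathcal T\otimes D_c\mathbb C^2\otimes{\textstyle\bigwedge}^{k+2+a+c}\,\mathbb C^{2k}\otimes\mathcal O(d-2k-4-2a-2c),\tag{0.4}$$
where $\mathcal T$ is the tangent bundle. If $d\ge3k+1$, then no strand has higher cohomology, and $N_{k-2}$ follows. If $2k+4\le d\le 3k$, then the global sections of $\mathbb B$ supply more linear syzygies than $e(d,k)$. We show that these syzygies persist on smooth surfaces.

Several ingredients are borrowed. The degeneration to a translation scroll is due to Gross and Popescu [8]. The description of Koszul homology on symmetric products comes from Voisin [19] and Ein and Lazarsfeld [5]. Aprodu, Farkas, Papadima, Raicu, and Weyman [1] applied a Buchsbaum–Rim complex on projective space to the syzygies of a degenerate K3 surface, and Park [17] recast their argument on symmetric products. Section 4 is an elliptic counterpart of that work. The syzygies attached to rank two bundles go back to Koh and Stillman [10] and Voisin [19]; see also [2]. We deform bundles by Mukai's argument [15].

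The scroll is described in section 2 and the complex $\mathbb B$ in section 3. The upper bound for $\beta_{k-1,k}$ is in section 4. The lower bound occupies sections 5 and 6. All calculations are made over $\mathbb C$.

## 1. Preliminary results.

We write $S_a$, $D_a$, and $\bigwedge^a$ for symmetric, divided, and exterior powers. In characteristic zero, $D_a\cong S_a$. These functors are zero for $a<0$, and $\binom nj=0$ for $j<0$.

**Notation.** Let $U$ be a vector space of dimension $d$, regarded as the linear forms on $\mathbb P(U)$. For $k\ge2$, let
$$\delta:{\textstyle\bigwedge}^{k-1}U\otimes U\to{\textstyle\bigwedge}^{k-2}U\otimes S_2U$$
be the Koszul differential. If $X\subset \mathbb P(U)$ is a closed subscheme and $I_2(X)$ is the space of quadrics containing it, put
$$Z_k(X)=\delta^{-1}\left({\textstyle\bigwedge}^{k-2}U\otimes I_2(X)\right).$$
This space contains the Koszul boundaries, which form a copy of $\bigwedge^kU$. For an abelian surface embedded by a complete linear system, $\beta_{k-1,k}=\dim Z_k(A)/\bigwedge^kU$.

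**Lemma 1.1.** *Let $L$ be very ample of type $(1,d)$ on $A$.*

(a) *If $i\le d-4$ and $j\ge i+3$, then $\beta_{i,j}=0$.*

(b) *If $2\le k\le d-3$, then $\beta_{k-1,k}-\beta_{k-2,k}=e(d,k)$.*

*Proof.* Let $M$ be the kernel of $U\otimes\mathcal O_A\to L$, and put $n=j-i\ge3$. Positive powers of $L$ have no higher cohomology. The usual kernel bundle calculation [2] therefore gives
$$\operatorname{Tor}_i(R,\mathbb C)_j\cong H^1\left({\textstyle\bigwedge}^{i+1}M\otimes L^{n-1}\right)\cong H^2\left({\textstyle\bigwedge}^{i+2}M\otimes L^{n-2}\right).$$
The last space is dual to $H^0(\bigwedge^{d-3-i}M\otimes L^{3-n})$. This is zero because $H^0(M)=0$ and $\bigwedge^mM\subset\bigwedge^{m-1}U\otimes M$ for $m\ge1$.

The Hilbert series of $R$ is $1+dt(1+t)/(1-t)^3$. Multiply by $(1-t)^d$, take the coefficient of $t^k$, and apply (a) to obtain (b). ∎

**Definition 1.2.** Given an alternating matrix $(\omega_{ij})_{0\le i,j\le k+1}$ with entries in $U$, define
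$$\gamma(\omega)=\sum_{1\le i<j\le k+1}(-1)^{i+j}\ \omega_{01}\wedge\cdots\widehat{\omega_{0i}}\cdots\widehat{\omega_{0j}}\cdots\wedge\omega_{0,k+1}\otimes\omega_{ij}\ \in\ {\textstyle\bigwedge}^{k-1}U\otimes U .$$

The coefficients of $\delta\gamma(\omega)$ are, up to sign, the quadrics $\omega_{0i}\omega_{jl}-\omega_{0j}\omega_{il}+\omega_{0l}\omega_{ij}$. Suppose that $\mathcal V$ is a rank two bundle on $X$ with $\bigwedge^2\mathcal V=\mathcal O_X(1)$, and that $\omega_{ij}=\sigma_i\wedge\sigma_j$ for sections $\sigma_i$ of $\mathcal V$. Then these quadrics vanish on $X$, so $\gamma(\omega)\in Z_k(X)$.

**Proposition 1.3** (Buchsbaum–Rim; see [6, Theorem A2.10]). *Let $\phi:\mathcal K\to\mathcal F$ be a surjection of vector bundles of ranks $2k$ and $k+1$. Then $\ker\phi$ has a left resolution with terms*
$${\textstyle\bigwedge}^{k+2+l}\mathcal K\otimes D_l\mathcal F^*\otimes\det\mathcal F^*,\qquad 0\le l\le k-2 .$$
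*The augmentation is given by Cramer's rule:*
$$\operatorname{Cr}(v_1\wedge\dots\wedge v_{k+2})=\sum_j(-1)^j\,v_j\otimes\phi(v_1)\wedge\cdots\widehat{\phi(v_j)}\cdots\wedge\phi(v_{k+2})\ \in\ \ker\phi\otimes\det\mathcal F .$$

**Notation.** Let $E$ be a smooth projective curve, $\mathcal L$ a line bundle on $E$, and $U=H^0(\mathcal L)$. Let $P=E^{(k)}$ be the variety of effective divisors $\xi$ of degree $k$. Write $\mathcal Q$ for the bundle on $P$ with fibers $H^0(\mathcal O_\xi)$, and $\mathcal D$ for the line bundle with fibers $\det H^0(\mathcal L|_\xi)$. The constant functions form a subbundle $\mathcal O\subset\mathcal Q$.

If $\xi=z_1+\dots+z_k$ is reduced, then the ordering identifies $\mathcal Q_\xi$ with $\mathbb C^k$ and $\mathcal D_\xi$ with $\bigotimes_i\mathcal L_{z_i}$. Each $H\in U$ has a norm $\prod_iH(z_i)$, which is a section of $\mathcal D\otimes\det\mathcal Q^*$. We regard an element of $\bigwedge^{k-1}U\otimes U$ as a section $\gamma(z_1,\dots,z_{k-1};z)$ on $E^k$ which alternates in the first $k-1$ variables.

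**Proposition 1.4** ([19], [5]). *The rule*
$$c_j=(-1)^{k-j}\gamma(z_1,\dots,\widehat{z_j},\dots,z_k;z_j),\qquad 1\le j\le k,$$
*identifies the space of $\gamma$ satisfying $\gamma(z_1,\dots,z_{k-2},z;z)=0$ with $H^0(P,\mathcal Q\otimes\mathcal D)$. It carries $\bigwedge^kU$ onto $H^0(P,\mathcal D)$.*

Indeed, $\mathcal Q$ is the direct image of the structure sheaf under the addition map $E^{(k-1)}\times E\to P$. The pullback of $\mathcal D$ is the product of the corresponding bundle on $E^{(k-1)}$ with $\mathcal L$, twisted down by the incidence divisor.

## 2. The translation scroll.

**Data 2.1.** Fix $d\ge7$. Let $E$ be an elliptic curve, $\tau\in E$ a point of infinite order, and $\mathcal L$ a line bundle of degree $d$. Put $U=H^0(\mathcal L)$ and embed $E$ in $\mathbb P(U)$. We also write $\tau$ for the translation, so that $(\tau^*f)(z)=f(z+\tau)$.

Let $T\subset\mathbb P(U)$ be the union of the lines joining $z$ to $z+\tau$, with its reduced structure. It is the image of the ruled surface
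$$\pi:\widetilde T=\mathbb P(\mathcal L\oplus\tau^*\mathcal L)\to E$$
under a map $\nu$. Let $E_0$ and $E_1$ be the sections of $\pi$ given by the quotients $\mathcal L$ and $\tau^*\mathcal L$.

**Observation 2.2.** *The surface $T$ has normal crossings along $E$. It is obtained from $\widetilde T$ by gluing $z\in E_1$ to $z+\tau\in E_0$. Its dualizing sheaf is trivial, $H^0(\mathcal O_T(1))=U$, and its Hilbert polynomial is $dm^2$.*

*Proof.* Every effective divisor of degree at most $6$ on $E$ imposes independent conditions on $U$. Hence $\nu$ is an immersion, and two rulings meet only at a common point of $E$. The two branches at $z\in E$ have distinct tangent planes, spanned by the divisors $2[z]+[z\pm\tau]$. This proves the gluing description and gives the exact sequence
$$0\to\mathcal O_T\to\nu_*\mathcal O_{\widetilde T}\to\mathcal O_E\to0 .$$
The sequence yields $H^0(\mathcal O_T(1))$ and the Hilbert polynomial. If $w$ is a fiber coordinate, then $dz\wedge dw/w$ has opposite residues along $E_0$ and $E_1$. It therefore trivializes the dualizing sheaf. ∎

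Let $\mathcal H$ be the locus, in the Hilbert scheme of $\mathbb P(U)$, of abelian surfaces embedded by a complete linear system of type $(1,d)$. The moduli space of $(1,d)$-polarized surfaces is irreducible, and its general member is very ample [3]. So $\mathcal H$ is irreducible and non-empty.

**Proposition 2.3** (Gross–Popescu [8]). *If $(E,\tau)$ is very general, then $T$ lies in the closure of $\mathcal H$.*

*Proof.* We recall the reason. Write $E=\mathbb C/(\mathbb Z+\mathbb Z\eta)$, and represent $U$ by the entire functions with $f(z+1)=f(z)$ and $f(z+\eta)=e^{-\pi id\eta-2\pi idz}f(z)$. When $\operatorname{Im}\sigma$ is large, the series
$$\Theta_f(z,y)=\sum_{m\in\mathbb Z}e^{\pi im(m-1)\sigma+2\pi imy}f(z+m\tau),\qquad f\in U,$$
are the theta functions of type $(1,d)$ for the lattice spanned by $(1,0)$, $(0,1)$, $(\eta,d\tau)$, and $(\tau,\sigma)$.

These periods fill an open subset of Siegel space. So, for very general $(\eta,\tau)$, the theta functions give an embedding for general $\sigma$. As $\sigma\to i\infty$, the series $\Theta_f$ tends to $f(z)+e^{2\pi iy}f(z+\tau)$. Any limit in the Hilbert scheme therefore contains $T$. It equals $T$ because the Hilbert polynomials agree. ∎

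From now on $(E,\tau)$ is as in Proposition 2.3.

**Definition 2.4.** Fix $k$ with $2\le k\le d-3$. Let $\beta(d,k)$ be the least value of $\beta_{k-1,k}$ on $\mathcal H$. By semicontinuity, it is attained on a dense open subset. Choose a curve in the closure of $\mathcal H$ which passes through $T$ and meets this subset. Normalize and complete it to obtain a flat family
$$\mathcal X\subset\mathbb P(U)\times\operatorname{Spec}\mathbb C[[q]]$$
with special fiber $T$. Let $\Lambda$ be the set of reductions modulo $q$ of those elements of $(\bigwedge^{k-1}U\otimes U)[[q]]$ which lie in $Z_k$ of the generic fiber.

These elements form a saturated submodule. Also, a quadric which vanishes on the generic fiber vanishes on $\mathcal X$. It follows that $\Lambda$ is a vector space with
$${\textstyle\bigwedge}^kU\subset\Lambda\subset Z_k(T)\qquad\text{and}\qquad\dim\Lambda/{\textstyle\bigwedge}^kU=\beta(d,k).\tag{2.5}$$

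## 3. The complex $\mathbb B$.

Retain Data 2.1 and the integer $k$. Put $s=d-2k-4$. For $\xi\in P=E^{(k)}$, let $\xi'$ be the translate of $\xi$ by $\tau$. Let $\mathcal Q_2$ and $\mathcal K$ be the bundles of rank $2k$ on $P$ with fibers
$$H^0(\mathcal O_{\xi+\xi'})\qquad\text{and}\qquad H^1(\mathcal O_E(-\xi-\xi'))=H^0(\mathcal O_E(\xi+\xi'))^* .$$
There is an exact sequence
$$0\to\mathcal O\to\mathcal Q_2\to\mathcal K\to\mathcal O\to0.\tag{3.1}$$
The middle map sends $c$ to the functional $\varphi\mapsto\sum_{\xi+\xi'}\operatorname{Res}(c\varphi\,dz)$. The last map is evaluation at $\varphi=1$.

Define $\rho:\mathcal Q_2\to\mathcal Q$ by
$$\rho(c)=\tau^*(c|_{\xi'})-c|_\xi .$$
This map is surjective on every fiber. Indeed, represent $b\in\mathcal Q_\xi$ by germs $b_x$, with $b_x=0$ for $x\notin\xi$. The sums $c_x=-\sum_{m\ge0}\tau^{m*}b_{x+m\tau}$ are finite because $\tau$ has infinite order, and they satisfy $\rho(c)=b$.

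**Definition 3.2.** Let $\mathcal Z=(\ker\rho)/\mathcal O\subset\mathcal K$ and $\mathcal F=\mathcal K/\mathcal Z$. These are vector bundles of ranks $k-1$ and $k+1$, and there is an exact sequence
$$0\to\mathcal Q\to\mathcal F\to\mathcal O\to0 .$$

**Proposition 3.3.** *The rule of Proposition 1.4 induces an injection*
$$Z_k(T)/{\textstyle\bigwedge}^kU\ \hookrightarrow\ H^0(P,\mathcal Z\otimes\mathcal D).$$

*Proof.* Let $\gamma\in Z_k(T)$. The polar form of a quadric containing $T$ vanishes at the pairs $(x,x)$ and $(x,x+\tau)$. Hence
$$\gamma(z_1,\dots,z_{k-2},x;y)+\gamma(z_1,\dots,z_{k-2},y;x)=0\qquad\text{for $y=x$ and for $y=x+\tau$.}$$
The first condition says that $\gamma$ defines a section $c$ of $\mathcal Q\otimes\mathcal D$. The second says that $c_i=c_j$ whenever $\xi$ is reduced and $z_j=z_i+\tau$.

The restriction map $\ker\rho\to\mathcal Q$ is an isomorphism away from the irreducible divisor where $\xi$ meets $\xi'$. At a general point of this divisor, $\xi$ is reduced and exactly one relation $z_j=z_i+\tau$ holds. The lift of $c$ takes the value $c_j$ at $z_j$ and the value $c_i$ at $z_i+\tau$. It is regular there if and only if $c_j-c_i$ is divisible by $z_j-z_i-\tau$, and this is the case. Thus $c$ lifts to a section of $\ker\rho\otimes\mathcal D$. Divide by $H^0(\mathcal D)=\bigwedge^kU$. ∎

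Fix $\xi_0\in P$, and let $\mathbb P=|\xi_0|\cong\mathbb P^{k-1}$. Put
$$K=H^0(\mathcal O_E(\xi_0+\xi_0'))^*,$$
a vector space of dimension $2k$. The universal divisor on $\mathbb P\times E$ has class $\mathcal O(1)\boxtimes\mathcal O_E(\xi_0)$. It follows that, on $\mathbb P$,
$$\mathcal K=K\otimes\mathcal O(-2),\qquad \mathcal D=\mathcal O(d-k),\qquad \mathcal Q/\mathcal O=\ker\left(\mathcal O(-1)^k\to\mathcal O\right)=\Omega_{\mathbb P}.$$
In particular, $\mathcal F^*|_{\mathbb P}$ has a filtration with factors $\mathcal O$, $\mathcal T$, $\mathcal O$, and $\det\mathcal F|_{\mathbb P}=\mathcal O(-k)$.

**Definition 3.4.** Let $\mathbb B$ be the resolution of Proposition 1.3 for $\mathcal K\to\mathcal F$, tensored with $\mathcal D$ and restricted to $\mathbb P$. It is an exact complex
$$0\to\mathbb B_{k-2}\to\dots\to\mathbb B_0\to\mathcal Z|_{\mathbb P}(d-k)\to0,\qquad \mathbb B_l={\textstyle\bigwedge}^{k+2+l}K\otimes D_l\mathcal F^*\otimes\mathcal O(s-2l).$$
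Put $W=H^0(\mathbb P,\mathcal Z(d-k))$, and let $W_0\subset W$ be the image of $H^0(\mathbb B_0)$.

The filtration of $\mathcal F^*$ filters $\mathbb B_l$ by the strands (0.4) with $a+c=l$. The strands do not depend on $E$ or $\tau$. Their cohomology is read from the Euler sequence
$$0\to S_{a-1}\mathbb C^k\otimes\mathcal O(a-1)\to S_a\mathbb C^k\otimes\mathcal O(a)\to D_a\mathcal T\to0.\tag{3.5}$$
The class of $\mathcal Z|_{\mathbb P}$ in the Grothendieck group is $2k[\mathcal O(-2)]-k[\mathcal O(-1)]-[\mathcal O]$. Therefore,
$$\chi(\mathbb P,\mathcal Z(d-k))=2k\binom{d-3}{k-1}-k\binom{d-2}{k-1}-\binom{d-1}{k-1}=\frac kd\,e(d,k).\tag{3.6}$$

It remains to pass from $\mathbb P$ back to $P$. The bundle $\mathcal Z$ is equivariant for the action of $E$ on $P$ by translation. Translation by a $d$-torsion point preserves $\mathcal L$, so the group $E[d]$ acts projectively on $H^0(P,\mathcal Z\otimes\mathcal D)$.

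**Lemma 3.7.**

(a) *The dimension of $H^0(P,\mathcal Z\otimes\mathcal D)$ is $\frac dk\dim W$.*

(b) *If $\Sigma\subset H^0(P,\mathcal Z\otimes\mathcal D)$ is an $E[d]$-stable subspace with image $\Sigma|_{\mathbb P}$ in $W$, then $\dim\Sigma\ge\frac dk\dim\Sigma|_{\mathbb P}$.*

*Proof.* Let $\mu:\mathbb P\times E\to P$ be the translation map. It is the base change of multiplication by $k$ on $E$ along the Abel–Jacobi map $P\to E$. Equivariance of $\mathcal Z$ gives
$$\mu^*(\mathcal Z\otimes\mathcal D)=\mathcal Z|_{\mathbb P}(d-k)\boxtimes\mathcal L'.$$
The line bundle $\mathcal L'$ is a product of $k$ translates of $\mathcal L$, so it has degree $dk$.

Let $\mathcal G$ be the direct image of $\mathcal Z\otimes\mathcal D$ on $E$. Its pullback under multiplication by $k$ is $W\otimes\mathcal L'$. Hence $H^1(\mathcal G)=0$ and $k^2\deg\mathcal G=dk\dim W$. This proves (a).

For (b), use $\mu^*$ to embed $\Sigma$ in $W\otimes H^0(\mathcal L')$. Each $y\in E[dk]$ acts on $H^0(\mathcal L')$ by an operator $\theta_y$, defined up to a scalar. The space $H^0(\mathcal L')$ is irreducible under these operators [3, Chapter 6]. For $y\in E[d]$, translation acts on $\Sigma$ through $1\otimes\theta_y$. It follows that
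$$\Sigma^+=\sum_{y\in E[dk]}(1\otimes\theta_y)\Sigma$$
is a sum of $[E[dk]:E[d]]=k^2$ translates of $\Sigma$. By irreducibility, $\Sigma^+=W'\otimes H^0(\mathcal L')$ for a subspace $W'$ of $W$. Restriction to $\mathbb P\times\{0\}$ shows that $W'$ contains $\Sigma|_{\mathbb P}$. Thus $k^2\dim\Sigma\ge dk\dim\Sigma|_{\mathbb P}$. ∎

## 4. The case $d\ge 3k+1$.

**Theorem 4.1.** *If $k\ge2$ and $d\ge3k+1$, then $\beta(d,k)=e(d,k)$.*

*Proof.* By (3.5), each strand of $\mathbb B_l$ is resolved by sums of line bundles $\mathcal O(m)$ with
$$m\ \ge\ s-2l\ \ge\ s-2(k-2)\ =\ d-4k\ \ge\ 1-k .$$
These line bundles have no higher cohomology on $\mathbb P^{k-1}$. The same is then true of each $\mathbb B_l$, and of $\mathcal Z|_{\mathbb P}(d-k)$. So (3.6) gives $\dim W=\frac kd\,e(d,k)$.

Now (2.5), Proposition 3.3, and Lemma 3.7(a) give $\beta(d,k)\le e(d,k)$. The opposite inequality follows from Lemma 1.1(b). ∎

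## 5. Lift syzygies from the scroll.

Throughout sections 5 and 6 we assume that $k\ge4$ and $s=d-2k-4\ge0$.

**Theorem 5.1.** *Under these hypotheses,*
$$\beta(d,k)\ \ge\ e(d,k)+\frac dk\binom{2k}{3k-d}.$$

*Proof.* In Definition 5.2 we write down elements $\gamma_{X,Y}$ of $\bigwedge^{k-1}U\otimes U$. Lemma 5.3 shows that they lie in $\Lambda$. Let $\Sigma$ be the span of their images in $H^0(P,\mathcal Z\otimes\mathcal D)$. By (2.5) and Proposition 3.3, $\beta(d,k)\ge\dim\Sigma$.

Translation by $E[d]$ permutes the data of Definition 5.2, so $\Sigma$ is $E[d]$-stable. Lemma 6.3 gives $\Sigma|_{\mathbb P}=W_0$, and Lemma 6.4 gives
$$\dim W_0=\frac kd\,e(d,k)+\binom{2k}{3k-d}.$$
Apply Lemma 3.7(b). ∎

**Definition 5.2.** A pair $(X,Y)$ of effective divisors on $E$ is *admissible* if $X$ is reduced of degree $k+2$, $Y$ has degree $s$, and $X+\tau^*X+Y$ is the divisor of a section $H\in U$. Choose such an $H$ and a basis $g_0=1,g_1,\dots,g_{k+1}$ of $H^0(\mathcal O_E(X))$. Put
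$$\omega_{ij}=H\cdot(g_i\,\tau^*g_j-g_j\,\tau^*g_i)\in U\qquad\text{and}\qquad\gamma_{X,Y}=\gamma(\omega).$$
We allow all choices of $H$ and of the basis.

**Lemma 5.3.** *If $(X,Y)$ is admissible, then $\gamma_{X,Y}\in\Lambda$.*

*Proof.* We exhibit $\gamma_{X,Y}$ as a limit of cycles which come from simple rank two bundles on $T$. We then deform those bundles to $\mathcal X$.

*Step 1. A family of bundles on $E$.* Put $B=\mathcal O_E(X)$ and $C=\mathcal L\otimes B^{-1}$. Multiplication by $H$ is a map $h:\tau^*B\to C$ whose zero divisor is $Y$. Fix $\epsilon\in\operatorname{Ext}^1(C,B)$. For $t\in\mathbb C$, let
$$0\to B\to F_t\xrightarrow{\ \lambda_0\ }C\to0$$
be the extension with class $t\epsilon$. Then $\det F_t=\mathcal L$, $H^1(F_t)=0$, and $h^0(F_t)=d$.

The degree zero bundle $\tau^*C^{-1}\otimes C$ is non-trivial, so it has no cohomology. Hence $h$ extends uniquely to a map $\lambda_1:\tau^*F_t\to C$, which depends algebraically on $t$.

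The map $\lambda_1$ can vanish only at a point $y$ of $Y$. It does so exactly when $t\,\tau^*\epsilon$ is in the kernel of
$$h:H^1(\tau^*C^{-1}\otimes\tau^*B)\to H^1(\tau^*C^{-1}\otimes C(-y))\cong\mathbb C .$$
A non-zero map of line bundles on a curve is surjective on $H^1$. We may therefore choose $\epsilon$ so that $\lambda_1$ is surjective for all $t\neq0$. Define
$$\Psi_t:H^0(F_t)\to H^0(C),\qquad\Psi_t(\sigma)=\lambda_0\sigma-\lambda_1\tau^*\sigma .$$

At $t=0$ we have $F_0=B\oplus C$. The map $\Psi_0$ is surjective, and its kernel has the basis $\sigma_i=(g_i,H\tau^*g_i)$, with $\sigma_i\wedge\sigma_j=\omega_{ij}$. So $\Psi_t$ is surjective for $t$ near $0$, and this basis extends to a basis $\sigma_i(t)$ of $\ker\Psi_t$. Put $\omega_{ij}(t)=\sigma_i(t)\wedge\sigma_j(t)\in U$. The space $\Lambda$ is closed. It thus suffices to prove that $\gamma(\omega(t))\in\Lambda$ for small $t\ne0$. Fix such a $t$, and write $F$ for $F_t$.

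*Step 2. A bundle on $T$.* The surjections $\lambda_0$ and $\lambda_1$ exhibit $F$ and $\tau^*F$ as extensions of $C$ by $\mathcal L\otimes C^{-1}$ and by $\tau^*\mathcal L\otimes C^{-1}$. The two extension classes together form an element of
$$H^1\left(E,C^{-2}\otimes(\mathcal L\oplus\tau^*\mathcal L)\right)=\operatorname{Ext}^1_{\widetilde T}\left(\pi^*C,\pi^*C^{-1}(1)\right).$$
Let
$$0\to\pi^*C^{-1}(1)\to\widetilde{\mathcal V}\to\pi^*C\to0$$
be the corresponding extension. It restricts to $F$ on $E_0$ and to $\tau^*F$ on $E_1$, compatibly with determinants. By Observation 2.2, it descends to a bundle $\mathcal V$ on $T$ with $\mathcal V|_E=F$ and $\bigwedge^2\mathcal V=\mathcal O_T(1)$.

The sheaf $\mathcal O(-E_0-E_1)$ is the relative canonical sheaf of $\pi$. So $\widetilde{\mathcal V}(-E_0-E_1)$ has zero direct image, and its first higher direct image is $C$. The sequence
$$0\to\nu_*\widetilde{\mathcal V}(-E_0-E_1)\to\mathcal V\to F\to0$$
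now gives
$$0\to H^0(\mathcal V)\to H^0(F)\to H^0(C)\to H^1(\mathcal V)\to0 .$$
The middle map is the sum of the residues along $E_0$ and $E_1$, which is $\pm\Psi_t$. Thus $H^0(\mathcal V)=\ker\Psi_t$ and $H^1(\mathcal V)=0$.

*Step 3. The bundle $\mathcal V$ is simple.* On each ruling, $\widetilde{\mathcal V}$ is $\mathcal O(1)\oplus\mathcal O$. An endomorphism $\varphi$ of $\mathcal V$ therefore preserves $\pi^*C^{-1}(1)$ and acts on it by a scalar. Subtract this scalar from $\varphi$.

Now $\varphi|_E$ kills $\ker\lambda_0=B$, and it kills the line subbundle of $F$ whose pullback by $\tau$ is $\ker\lambda_1$. These two subbundles are distinct, because $\lambda_1$ restricts to $h\ne0$ on $\tau^*B$. Hence $\varphi|_E=0$. The pullback of $\varphi$ is then a section of $\mathcal End(\widetilde{\mathcal V})(-E_0-E_1)$. This bundle has no sections on any ruling, so $\varphi=0$.

*Step 4. Deform.* The obstructions to extending $\mathcal V$, with determinant $\mathcal O(1)$, to the successive infinitesimal neighborhoods of $T$ in $\mathcal X$ lie in $H^2(T,\mathcal End_0\mathcal V)$. Here $\mathcal End_0$ denotes trace-free endomorphisms. The dualizing sheaf of $T$ is trivial, so this space is dual to $H^0(\mathcal End_0\mathcal V)=0$. By Grothendieck's existence theorem, $\mathcal V$ extends to a bundle on $\mathcal X$ with determinant $\mathcal O_{\mathcal X}(1)$.

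The sections $\sigma_i(t)$ lift because $H^1(\mathcal V)=0$. Also, $H^0(\mathcal O_{\mathcal X}(1))=U[[q]]$, because $H^0(\mathcal O_T(1))=U$. Apply Definition 1.2 to the wedge products of the lifted sections. The result is a cycle on the generic fiber which reduces to $\gamma(\omega(t))$ modulo $q$. ∎

## 6. Count the lifted syzygies.

For $\xi\in\mathbb P$, let $u_\xi$ be a section of $\mathcal O_E(\xi_0)$ with divisor $\xi$. For $x\in E$, let $\ell_x$ be the linear form $\xi\mapsto u_\xi(x)$ on $\mathbb P$, and let $\kappa_x\in K$ be evaluation at $x$. Both are defined up to a scalar. Put
$$\ell_Y=\prod_{y\in Y}\ell_y\qquad\text{and}\qquad\kappa_X=\kappa_{x_1}\wedge\dots\wedge\kappa_{x_{k+2}}\quad\text{for } X=x_1+\dots+x_{k+2}.$$
Recall that $H^0(\mathbb B_0)=\bigwedge^{k+2}K\otimes H^0(\mathcal O_{\mathbb P}(s))$.

**Lemma 6.1.** *If $(X,Y)$ is admissible, then the image of $\gamma_{X,Y}$ in $W$ is a non-zero scalar times the image of $\kappa_X\otimes\ell_Y\in H^0(\mathbb B_0)$.*

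*Proof.* It suffices to compare the two sections at a general point $\xi=z_1+\dots+z_k$ of $\mathbb P$. Write $\Delta g=\tau^*g-g$, and put
$$\Gamma_\xi=\det\begin{bmatrix}g_1&\cdots&g_{k+1}\\ \Delta g_1(z_1)&\cdots&\Delta g_{k+1}(z_1)\\ \vdots&&\vdots\\ \Delta g_1(z_k)&\cdots&\Delta g_{k+1}(z_k)\end{bmatrix}\ \in\ H^0(\mathcal O_E(X)).$$
For $g\in H^0(\mathcal O_E(X))$, let $\bar g\in\mathcal K_\xi$ be the image of $g|_{\xi+\xi'}$ under (3.1). Since $\Delta\Gamma_\xi$ vanishes at every $z_i$, the element $\bar\Gamma_\xi$ lies in $\mathcal Z_\xi$. It alternates in the $z_i$. Thus $\xi\mapsto\bar\Gamma_\xi$ is a rational section $\bar\Gamma$ of $\mathcal Z\otimes\det\mathcal Q=\mathcal Z\otimes\det\mathcal F$.

We have $\omega_{0j}=H\Delta g_j$ and $\omega_{ij}=H(g_i\Delta g_j-g_j\Delta g_i)$. Laplace expansion along two rows shows that the section of Proposition 1.4 attached to $\gamma_{X,Y}$ has coordinates
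$$c_j=(-1)^k\prod_iH(z_i)\cdot\Gamma_\xi(z_j).$$
The divisor of $H$ is $X+\tau^*X+Y$. Hence, up to a non-zero constant, the image of $\gamma_{X,Y}$ in $W$ is
$$\ell_Y\cdot\prod_{x\in X}\ell_x\ell_{x-\tau}\cdot\bar\Gamma.\tag{6.2}$$

We now apply Cramer's rule. Let $v_x\in\mathcal K_\xi$ be the functional $\varphi\mapsto\varphi(x)$. The elements of $H^0(\mathcal O_E(\xi+\xi'))$ are the quotients of elements of $K^*$ by $u_\xi(z)u_\xi(z-\tau)$. So, up to a constant, $\kappa_x=\ell_x\ell_{x-\tau}\,v_x$. The residue theorem gives
$$\bar g=-\sum_{x\in X}\operatorname{Res}_x(g\,dz)\,v_x .$$
The residue vectors of $g_1,\dots,g_{k+1}$ form a basis of the hyperplane of $\mathbb C^X$ on which the coordinates sum to zero. Therefore, up to a non-zero constant independent of $\xi$,
$$v_{x_1}\wedge\dots\wedge v_{x_{k+2}}=\bar g_1\wedge\dots\wedge\bar g_{k+1}\wedge v_{x_1}.$$

In $\mathcal F_\xi$, the element $\bar g_i$ becomes the vector $(\Delta g_i(z_j))_j$ of $\mathcal Q_\xi$, and $v_{x_1}$ becomes a lift of $1\in\mathcal F_\xi/\mathcal Q_\xi$. So $\operatorname{Cr}$ sends the right side to $\pm\bar\Gamma_\xi$. It follows that $\ell_Y\operatorname{Cr}(\kappa_X)$ is a non-zero constant times (6.2). ∎

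**Lemma 6.3.** *The images of the elements $\gamma_{X,Y}$ span $W_0$.*

*Proof.* The forms $\ell_y$ span $H^0(\mathcal O_{\mathbb P}(1))$, so the products $\ell_Y$ span $H^0(\mathcal O_{\mathbb P}(s))$. By Lemma 6.1, it suffices to fix $Y$ and show that the $\kappa_X$ with $(X,Y)$ admissible span $\bigwedge^{k+2}K$.

For distinct points $x_j$, admissibility is an equation $2(x_1+\dots+x_{k+2})=b$ in the group $E$, where $b$ depends on $Y$. A linear functional on $\bigwedge^{k+2}K$ is an alternating section $\psi(x_1,\dots,x_{k+2})$ of degree $2k$ in each variable. If it kills the admissible $\kappa_X$, then it vanishes on all solutions of the equation.

Fix any $x_1,\dots,x_{k+2}$. As a function of $x$, the expression $\psi(x_1+x,\dots,x_{k+2}+x)$ is a section of a line bundle of degree $2k(k+2)$. It vanishes at the $4(k+2)^2$ points where
$$2(k+2)x=b-2\sum_jx_j .$$
So it vanishes identically, and $\psi=0$. ∎

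**Lemma 6.4.** *The dimension of $W_0$ is $\dfrac kd\,e(d,k)+\dbinom{2k}{3k-d}$.*

*Proof.* By (3.5), every strand has $H^j=0$ for $1\le j\le k-3$. The same holds for every $\mathbb B_l$.

For $l\ge2$, the image of $\mathbb B_l\to\mathbb B_{l-1}$ is resolved by $\mathbb B_l,\dots,\mathbb B_{k-2}$. Its $H^1$ is zero, because $H^{1+j}(\mathbb B_{l+j})=0$ for $0\le j\le k-2-l$. It follows that
$$0\to H^0(\mathbb B_{k-2})\to\dots\to H^0(\mathbb B_0)\to W_0\to0$$
is exact. In view of (3.6),
$$\dim W_0-\frac kd\,e(d,k)=\sum_{l=0}^{k-2}(-1)^l\left(h^0(\mathbb B_l)-\chi(\mathbb B_l)\right).\tag{6.5}$$

Since $k\ge4$, all twists of the bundles in (3.5) have $H^1=0$. So both $h^0$ and $\chi$ are additive along (3.5) and along the filtration by strands. The factor $D_a\mathcal T$ occurs $l-a+1$ times in $D_l\mathcal F^*$. After telescoping, we may replace $D_l\mathcal F^*$ by $\bigoplus_{a=0}^lS_a\mathbb C^k\otimes\mathcal O(a)$ in the calculation of (6.5).

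On $\mathbb P^{k-1}$,
$$h^0(\mathcal O(m))-\chi(\mathcal O(m))=(-1)^k\dim S_{-m-k}\mathbb C^k .$$
Put $r=2l-s-k$, and note that $r\le l$. We obtain
$$\begin{aligned}h^0(\mathbb B_l)-\chi(\mathbb B_l)&=(-1)^k\binom{2k}{k+2+l}\sum_{a=0}^l\dim S_a\mathbb C^k\cdot\dim S_{r-a}\mathbb C^k\\&=(-1)^k\binom{2k}{k+2+l}\dim S_r\mathbb C^{2k}.\end{aligned}$$
Set $j=k-2-l$, so that $r=3k-d-2j$. The right side of (6.5) becomes
$$\sum_{j=0}^{k-2}(-1)^j\binom{2k}j\dim S_{3k-d-2j}\mathbb C^{2k}.$$
Since $3k-d\le k-4$, terms with $j>k-2$ would be zero. So the sum is the coefficient of $t^{3k-d}$ in
$$\frac{(1-t^2)^{2k}}{(1-t)^{2k}}=(1+t)^{2k}.\qquad∎$$

## 7. The linear part of the minimal resolution.

**Theorem 7.1.** *Let $p\ge0$, and consider complex abelian surfaces embedded by a complete linear system of type $(1,d)$.*

(a) *If $d\ge3p+7$, then the general surface satisfies $N_p$, and $\beta_{i,i+1}=e(d,i+1)$ for $1\le i\le p+1$.*

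(b) *If $d\le3p+6$, then no surface satisfies $N_p$.*

(c) *If $2k+4\le d\le3k$, then every surface has $\beta_{k-2,k}\ge\frac dk\binom{2k}{3k-d}$.*

*Proof.* (a) Every $k$ with $2\le k\le p+2$ satisfies $d\ge3k+1$. By Theorem 4.1, the equalities $\beta_{k-1,k}=e(d,k)$ hold simultaneously on a dense open subset of $\mathcal H$. On this subset, Lemma 1.1(b) gives $\beta_{k-2,k}=0$. Lemma 1.1(a) disposes of the remaining $\beta_{i,j}$ with $i\le p$ and $j\ge i+3$.

(c) The hypothesis forces $k\ge4$. Every surface has $\beta_{k-1,k}\ge\beta(d,k)$. Combine Theorem 5.1 with Lemma 1.1(b).

(b) If $d\le6$, then $\dim S_2U<4d=h^0(L^2)$, and $N_0$ fails. Suppose that $d\ge7$, and put $k=\lceil d/3\rceil$. Then $k-2\le p$, so it suffices to show that $\beta_{k-2,k}>0$.

If $d\ge2k+4$, this follows from (c). Otherwise $(d,k)$ is one of
$$(7,3),\quad(8,3),\quad(9,3),\quad(10,4),\quad(11,4),\quad(13,5).$$
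In each of these cases $k(d-k)(d-2k)<(d-1)(d-2)$. So $e(d,k)<0$ by (0.1), and Lemma 1.1(b) completes the proof. ∎

**Corollary 7.2.** *Let $d\ge10$. The general surface of type $(1,d)$ satisfies $N_{\lfloor d/2\rfloor-4}$ if and only if $d$ is $10$, $11$, or $13$. For every other $d\ge10$, this property fails for all surfaces of type $(1,d)$.*

*Proof.* The inequality $d\ge3(\lfloor d/2\rfloor-4)+7$ holds for these three values and for no other $d\ge10$. ∎

**Example.** The first counterexample to the conjecture has $d=12$. The general surface satisfies $N_1$, with $\beta_{1,2}=30$ and $\beta_{2,3}=104$. The Hilbert function gives $\beta_{3,4}-\beta_{2,4}=81$. On the other hand, for $k=4$ the space $W_0\cong\bigwedge^6\mathbb C^8$ has dimension $28$, and so $\beta_{3,4}\ge3\cdot28=84$. Every embedded surface of type $(1,12)$ therefore has $\beta_{2,4}\ge3$.

**Example.** The general surface of type $(1,13)$ satisfies $N_2$, with
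$$\beta_{1,2}=39,\qquad\beta_{2,3}=169,\qquad\beta_{3,4}=260 .$$
The bound of [18] gives $N_2$ only for $d\ge17$.

**Example.** Let $d=2k+4$ with $k\ge4$. The conjecture predicts that $\beta_{k-2,k}=0$. Theorem 7.1(c) gives
$$\beta_{k-2,k}\ \ge\ \frac{2k+4}{k}\binom{2k}{k-4}.$$
This bound is $28$ for $d=14$, and it grows exponentially with $d$.
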